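\documentclass[a4paper,reqno,11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsthm,amssymb,amsmath,bm}

\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Def}[Th]{Definition}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Rk}[Th]{Remark}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sep}{\mathrm{Sep}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\vrad}{\operatorname{vrad}}
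\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\bsig}{{\bm{\sigma}}}
\newcommand{\btau}{{\bm{\tau}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The entanglement threshold of random states and the volume of the separable states: sharp constants from the tensor Harish-Chandra--Itzykson--Zuber integral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tracing out an $s$-dimensional environment from a random pure state leaves a mixed state on $(\bC^N)^{\otimes D}$. Aubrun, Szarek and Ye showed that this state turns from entangled to separable at a threshold, which they located between $cN^{2D-1}$ and $CN^{2D-1}\log^2N$. We prove that for every $D\ge2$ the threshold is asymptotic to $N^{2D-1}/\Lambda_D^2$, with an explicit constant $\Lambda_D$. For two parties it is $(0.0776\ldots+o(1))N^3$. We also determine the asymptotic volume radius of the set of separable states, previously known up to a constant factor. The separable decomposition is constructed from a deformation of the tensor Harish-Chandra--Itzykson--Zuber integral, expanded over trace invariants.
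\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{The problem.}
Fix $D\ge2$, and consider $D$ quantum systems of dimension $N$. Their joint space $(\bC^N)^{\otimes D}$ has dimension $M=N^D$. A state on it is \emph{separable} if it is a convex combination of product states, and \emph{entangled} otherwise. We write $\Sep$ for the set of separable states.

The standard model of a random mixed state is the partial trace over $\bC^s$ of a uniform unit vector of $(\bC^N)^{\otimes D}\otimes\bC^s$. Equivalently, this \emph{random induced state} is
\be\label{eq:induced}
\rho_s=\frac{YY^*}{\Tr YY^*}\;,
\ee
where $Y$ is an $M\times s$ matrix of independent standard complex Gaussians. How large must the environment be for $\rho_s$ to be separable? We show that as $N\to\infty$ the transition takes place at
\be\label{eq:threshold}
s_*=\frac{N^{2D-1}}{\Lambda_D^2}\;,\qquad
\Lambda_D^2=2D\,\min_{y>0}\Bigl(1+\frac{2D}{y}\Bigr)\log(1+y)\;.
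\ee
Numerically, $\Lambda_2\approx3.588$ and $\Lambda_3\approx4.80$. The same constant gives the proportion of states that are separable:
\be\label{eq:volintro}
\biggl(\frac{\vol(\Sep)}{\vol(\text{all states})}\biggr)^{1/(M^2-1)}\sim\; e^{1/4}\,\Lambda_D\,N^{-(D-1)/2}\;.
\ee

\paragraph{Motivations.}
Whether entanglement is typical has been studied since \.Zyczkowski, Horodecki, Sanpera and Lewenstein asked for the volume of $\Sep$ \cite{ZHSL}. Szarek \cite{Sza} and Aubrun and Szarek \cite{AS06} brought convex geometry to this question. For fixed $D$, the left hand side of \eqref{eq:volintro} was determined in \cite{AS06} up to a constant factor, see also \cite[Chapter 9]{AS17}.

For induced states and $D=2$, Hayden, Leung and Winter \cite{HLW} proved entanglement for $s$ up to almost $N^2$, and separability for $s$ of order $N^4$. Aubrun, Szarek and Ye \cite{ASY} then proved that there is a sharp threshold $s_0$, and that
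\be\label{eq:ASY}
c_D\,N^{2D-1}\le s_0\le C_D\,N^{2D-1}\log^2N\;.
\ee
These are the best bounds we know of. The upper bound comes from the $MM^*$ estimate, which applies to general convex bodies and loses a logarithm. It leaves open whether $s_0$ has order $N^{2D-1}$, and it exhibits no separable decomposition. By contrast, exact thresholds are known for the usual relaxations of separability when $D=2$: partial transposition \cite{Aub}, realignment \cite{AN}, and, up to constant factors, $k$-extendibility \cite{Lan}. All of these have order $N^2$, so they say nothing about the actual transition.

Our approach starts from the tensor HCIZ integral of Collins, Gurau and Lionni \cite{CGL},
\be\label{eq:HCIZ}
I_{D,N}(t,A,B)=\bE_U\exp\bigl(t\Tr(AUBU^*)\bigr)\;,\qquad U=U^{(1)}\otimes\dots\otimes U^{(D)}\;,
\ee
where the $U^{(c)}$ are independent Haar unitaries of size $N$. They expand it over trace invariants indexed by one permutation for each \emph{color} $c\in\{1,\dots,D\}$, and order the terms by powers of $1/N$. In \cite{CGL2} they apply this expansion to the detection of entanglement. We use it to certify separability.

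If $B$ is a pure product state, $t>0$ and $A$ is self-adjoint, the gradient of \eqref{eq:HCIZ} in $A$ is a positive combination of product states. Its expansion begins with a multiple of the identity, followed by a term which is essentially a multiple of $A$. For random $A$ and $t$ of order $\sqrt N$, each further order is smaller by about $N^{-(D-1)/2}$. If the remainder can be absorbed, we obtain a separable decomposition of a perturbation of the identity in the direction $A$. To reach the optimal constant, we deform $B$ so that the integral concentrates on near-maximizers of $\Tr(AUBU^*)$.

\paragraph{Final comments.}
A few words on sources and scope are in order.
\begin{description}
\item{\emph{What is taken from \cite{CGL}.}} We use the integral, its expansion with one permutation per color, and the power counting. We compute the first three orders and bound the rest by a second moment. The Hurwitz numbers of \cite{CGL} are not needed.

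\item{\emph{What is taken from spin glasses.}} The number $\Lambda_D/\sqrt{2D}$ is the ground state energy of the pure spherical $2D$-spin model \cite{CS,ABC}. A second moment computation conditioned on the value and the gradient is an idea of Subag \cite{Sub}. Second moments of Gaussian likelihood ratios are standard for spiked tensors \cite{MRZ}. Our upper bound on the maximum over product states is a Kac--Rice computation of the type made in \cite{ABC,McK}, and closely related maxima are evaluated in \cite{Sub2,DM,BS}. The main new point is that this maximum also governs the dual problem, namely membership in $\Sep$.

\item{\emph{What is taken from \cite{ASY}.}} The formulation in terms of a gauge, and the passage from Gaussian matrices to induced states (Lemma~\ref{lem:transfer}), are theirs.

\item{\emph{The case $D=1$.}} Every state is then separable, and the threshold has no analogue. Accordingly, the small parameter $N^{-(D-1)/2}$ of the expansion becomes $1$.

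\item{\emph{Other regimes.}} We keep $D$ fixed and the local dimensions equal. We do not treat a growing number of qubits, nor the size of the corrections to \eqref{eq:threshold}.
\end{description}

\paragraph{Plan of the paper.}
Sec.~\ref{sec:prereq} collects the facts we use on separable operators, trace invariants and Gaussian variables. In Sec.~\ref{sec:deform} we define the deformed integral, compute its two-point function exactly, and control its expansion.

Sec.~\ref{sec:asympt} contains the main result, Thm.~\ref{thm:main}, which evaluates the gauge and the support function of $\Sep$ in a Gaussian direction. The threshold \eqref{eq:threshold} follows in Thm.~\ref{thm:threshold}. In Sec.~\ref{sec:volume} we interpret the result geometrically and prove \eqref{eq:volintro}.

\section{Preliminaries and first identities}\label{sec:prereq}

\subsection{Notations}

Throughout, $D\ge2$ is fixed, $N\ge3$, and limits are taken as $N\to\infty$. Positive constants $c,C$ may depend on $D$ and on the parameters $\kappa,\lambda$ of Sec.~\ref{sec:deform}, but not on $N$. We set $(N)_n=N(N+1)\cdots(N+n-1)$.

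Let $\bH$ be the real space of self-adjoint operators on $(\bC^N)^{\otimes D}$, with inner product $\la A,B\ra=\Tr AB$, and let $\bH_0$ be its traceless part. The trace, Hilbert--Schmidt and operator norms are $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|_\infty$. The subspace $\cV\subset\bH_0$ is spanned by the products $A_1\otimes\dots\otimes A_D$ in which every factor is traceless. It has dimension $(N^2-1)^D$, and $\sP$ is the orthogonal projection onto it.

For a $D$-tuple $x=(x_1,\dots,x_D)$ of unit vectors of $\bC^N$ we set
\[
\Pi_x=x_1x_1^*\otimes\dots\otimes x_Dx_D^*\;,
\]
and $dx$ is the uniform probability measure on such tuples. Given $x$ and $y$, we write
\[
u_c=|x_c^*y_c|^2\;,\qquad Z=\prod_{c=1}^Du_c=\la\Pi_x,\Pi_y\ra\;.
\]
Under $dx\,dy$, the vector $u=(u_c)$ has law $d\nu(u)=\prod_c(N-1)(1-u_c)^{N-2}du_c$ on $(0,1)^D$, and $\int Z\,d\nu=1/M$.

Finally, $G$ is a standard Gaussian vector of $\bH$, that is, a GUE matrix with entries of variance one. Its projections onto $\bH_0$ and $\cV$ are $G_0$ and $X=\sP G$. We will use the standard estimates $\bE\|G\|_\infty\le C\sqrt M$ and $\bE\|G_0\|_1\ge cM^{3/2}$, and the convergence $\|G_0\|_2/M\to1$ in $L^1$.

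\subsection{The separable cone}

Let $\cC$ be the convex cone generated by the $\Pi_x$. It is closed, and $\Sep$ is its section by the hyperplane of trace one. For $B\in\bH$ we define
\be\label{eq:rh}
\sr(B)=\min\Bigl\{t\in\bR\;\Big|\;B+\frac tM\one\in\cC\Bigr\}\;,\qquad \sh(B)=\max_x\,\la\Pi_x,B\ra\;.
\ee
On $\bH_0$ these are the gauge and the support function of the convex body $\Sep-\one/M$. In particular, a state $\rho$ is separable if and only if $\sr(\rho-\one/M)\le1$. For an entangled state, $\sr(\rho)=\sr(\rho-\one/M)-1$ is the random robustness of Vidal and Tarrach \cite{VT}. Both functions are positively homogeneous and subadditive on $\bH$, and nonnegative on $\bH_0$. That $\sr$ is finite follows from the next theorem.

\begin{Th}[Gurvits--Barnum \cite{GB}]
If $B\in\bH$ and $\|B\|_2\le2^{1-D/2}$, then $\one+B\in\cC$. Consequently, for all $B\in\bH$,
\be\label{eq:GB}
\sr(B)\le2^{D/2-1}M\,\|B\|_2\;.
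\ee
\end{Th}

For $D=2$ there is a better bound on the orthogonal complement of $\cV$. If $\sP B=0$, we have an orthogonal decomposition $B=B_1\otimes\one+\one\otimes B_2$. Since $(B_1+\|B_1\|_\infty\one)\otimes\one\in\cC$ and $\|B_1\|_\infty\le\|B\|_2/\sqrt N$, and similarly for $B_2$, we get
\be\label{eq:local}
\sr(B)\le 2MN^{-1/2}\,\|B\|_2\qquad(D=2,\ \sP B=0)\;.
\ee

For $B\in\bH_0$, the operator $B+\sr(B)\one/M$ lies in $\cC$ and has trace $\sr(B)$. Pairing it with $B$ gives
\be\label{eq:duality}
\|B\|_2^2\le\sr(B)\,\sh(B)\qquad(B\in\bH_0)\;.
\ee
Our main theorem will say that \eqref{eq:duality} is asymptotically an equality for $B=G_0$.

\subsection{Trace invariants and moments of the tensor HCIZ integral}

For $\bsig=(\sigma_1,\dots,\sigma_D)\in S_n^D$, the trace invariant $\Tr_\bsig(A_1,\dots,A_n)$ is obtained by contracting, for each color $c$, the second index of color $c$ of $A_i$ with the first index of color $c$ of $A_{\sigma_c(i)}$. We write $\Tr_\bsig(A)$ when all the arguments equal $A$. For $n\le N$, the moments of \eqref{eq:HCIZ} are \cite[Section 2.4]{CGL}
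\be\label{eq:CGL}
\bE_U\bigl[\Tr(AUBU^*)\bigr]^n=\sum_{\bsig,\btau\in S_n^D}\Tr_\bsig(A)\,\Tr_{\btau^{-1}}(B)\prod_{c=1}^DW^{(N)}(\sigma_c\tau_c^{-1})\;,
\ee
where $W^{(N)}$ is the unitary Weingarten function.

\begin{Prop}\label{prop:moments}
For $n\le N$ and $A_1,\dots,A_n\in\bH$,
\be\label{eq:moments}
\int\prod_{i=1}^n\la\Pi_x,A_i\ra\,dx=\frac1{(N)_n^D}\sum_{\bsig\in S_n^D}\Tr_\bsig(A_1,\dots,A_n)\;.
\ee
If $A_i\in\cV$, only the $\bsig$ such that no $\sigma_c$ fixes $i$ contribute.
\end{Prop}

\begin{proof}
Take $B=\Pi_x$ in \eqref{eq:CGL}. All its trace invariants equal $1$, so the sum over $\btau$ gives $(\sum_{\pi\in S_n}W^{(N)}(\pi))^D$. Choosing $A=\one$ shows that this factor is $(N)_n^{-D}$, and \eqref{eq:moments} follows by polarization. A fixed point $\sigma_c(i)=i$ takes the partial trace of $A_i$ over the color $c$, which vanishes on $\cV$.
\end{proof}

Formula \eqref{eq:moments} also holds for a single color, and we will use it in that form too.

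\subsection{Gaussian calculus}

We refer to \cite{Jan} for Wiener chaos. Let $H_k$ be the monic Hermite polynomials. For $|t|<1$, the density of $\mathcal N(ta,1-t^2)$ with respect to $\mathcal N(0,1)$ is the Mehler kernel
\be\label{eq:mehler}
\sM_t(a,g)=\frac1{\sqrt{1-t^2}}\exp\Bigl(\frac{2tag-t^2(a^2+g^2)}{2(1-t^2)}\Bigr)=\sum_{k\ge0}\frac{t^k}{k!}H_k(a)H_k(g)\;.
\ee
If $g,g'$ are jointly Gaussian and standard with correlation $\varrho$, then $\bE H_k(g)H_l(g')=\delta_{kl}\,k!\,\varrho^k$. Therefore, for $0\le\kappa<1$,
\be\label{eq:mehler2}
\bE\bigl[\sM_{\sqrt\kappa}(a,g)\,\sM_{\sqrt\kappa}(a,g')\bigr]=\sM_{\kappa\varrho}(a,a)=\frac1{\sqrt{1-\kappa^2\varrho^2}}\exp\Bigl(\frac{\kappa\varrho\,a^2}{1+\kappa\varrho}\Bigr)\;.
\ee

We also need a contraction principle. If $T:\cV\to\cV$ is linear with operator norm $\|T\|$, then
\be\label{eq:contraction}
\bE\,\sr(TX)\le\|T\|\;\bE\,\sr(X)\;.
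\ee
Indeed, when $\|T\|\le1$ the vector $X$ has the law of $TX$ plus an independent centered Gaussian, and Jensen's inequality applies.

\subsection{The constant $\Lambda_D$}

Set $p=2D$ and
\[
\chi(y)=\log(1+y)-\frac{y(y+p)}{p(1+y)}\;,\qquad\text{so that}\qquad\chi'(y)=\frac{y(p-2-y)}{p(1+y)^2}\;.
\]
The function $\chi$ vanishes at $0$, increases up to $p-2$, and then decreases to $-\infty$. It thus has a unique positive zero $y_*$, and $y_*>p-2$. The derivative of $(1+p/y)\log(1+y)$ is $-p\chi(y)/y^2$, so the minimum in \eqref{eq:threshold} is attained at $y_*$. Using $\chi(y_*)=0$ we find
\be\label{eq:Lambda}
\Lambda_D=\frac{y_*+p}{\sqrt{1+y_*}}\;.
\ee

\section{A deformation of the tensor HCIZ integral}\label{sec:deform}

In this section we fix $\kappa\in(0,1)$ and $\lambda\in(0,\Lambda_D)$, and we set
\[
m=\lambda\sqrt{N-2}\;.
\]
We associate to $G$ an element $\Sigma$ of the separable cone, and show that it is well approximated by the first terms of its expansion.

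\subsection{The deformed integral}

For a unit vector $x_c\in\bC^N$ and $v\perp x_c$, let $\tau(x_c,v)=(x_cv^*+vx_c^*)/\sqrt2$. The map $v\mapsto\tau(x_c,v)$ is an $\bR$-linear isometry, and its image is orthogonal to $x_cx_c^*$. Let $T_{x,c}\subset\bH$ be the space obtained by replacing the $c$-th factor of $\Pi_x$ with all the possible $\tau(x_c,v)$, and let
\[
J_x=\bR\,\Pi_x\oplus T_{x,1}\oplus\dots\oplus T_{x,D}\;.
\]
This sum is orthogonal and has dimension $1+2D(N-1)$. The projection of $G$ onto $J_x$ records the value and the gradient at $x$ of the function $x\mapsto\la\Pi_x,G\ra$.

\begin{Def}
Let $L_x(G)$ be the density of the Gaussian law on $J_x$ with mean $\sqrt\kappa\,m\,\Pi_x$ and covariance $(1-\kappa)\,\mathrm{id}$, relative to the standard one, evaluated at the projection of $G$. For any orthonormal basis $(e_j)$ of $J_x$,
\be\label{eq:L}
L_x(G)=\prod_j\sM_{\sqrt\kappa}\bigl(m\la e_j,\Pi_x\ra,\la e_j,G\ra\bigr)\;.
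\ee
The \emph{deformed integral} is the operator
\be\label{eq:Sigma}
\Sigma=\int\Pi_x\,L_x(G)\,dx\;.
\ee
\end{Def}

Since $L_x>0$, we have $\Sigma\in\cC$ for every $G$.

\begin{Rk}
Let $\Xi$ be a standard Gaussian vector of $J_x$ and $B=m\Pi_x+i\,\Xi$. From $H_k(a)=\bE(a+ig)^k$ one obtains
\[
\Tr\Sigma=\bE_\Xi\Bigl[e^{-\kappa\Tr(B^2)/2}\,I_{D,N}(\sqrt\kappa,G,B)\Bigr]\;.
\]
Thus $\Sigma$ is a mixture of tensor HCIZ integrals with one insertion of $U\Pi_xU^*$. The imaginary part of the external tensor forces the gradient of $\la\Pi_x,G\ra$ to be small.
\end{Rk}

By \eqref{eq:mehler}, $L_x=\sum_k\kappa^{k/2}\ell_{x,k}$, where $\ell_{x,k}$ lies in the $k$-th Wiener chaos and does not depend on $\kappa$. Choosing $e_0=\Pi_x$, we have $\ell_{x,0}=1$, $\ell_{x,1}=m\la\Pi_x,G\ra$, and
\be\label{eq:l2}
\ell_{x,2}=q_x(G)-\bE\,q_x(G)\;,\qquad q_x(B)=\frac{m^2-1}2\la\Pi_x,B\ra^2-\frac12\sum_{j\ge1}\la e_j,B\ra^2\;.
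\ee
We write
\[
\Sigma_k=\int\Pi_x\,\ell_{x,k}\,dx\;,\qquad\Sigma_{\ge j}=\sum_{k\ge j}\kappa^{k/2}\Sigma_k\;,
\]
the series being orthogonal in $L^2$. A bar will denote the conditional expectation given $X=\sP G$, as in $\bar\Sigma=\bE[\Sigma\,|\,X]$. It removes the terms that involve partial traces of $G$. Note that $\bar\Sigma\in\cC$ almost surely, as $\cC$ is closed and convex.

For $D=2$, we denote by $B^\Gamma$ the transpose of $B$ on the second color. The map $\Gamma$ is an isometry of $\bH$ that preserves $\cC$, $\cV$ and $\one$. It therefore commutes with $\sP$ and preserves both $\sr$ and the law of $X$.

\begin{Prop}\label{prop:low}
We have $\bar\Sigma_0=\one/M$ and $\bar\Sigma_1=m\,(N)_2^{-D}X$. If $D=2$, then moreover
\be\label{eq:second}
\sP\bar\Sigma_2=\gamma\;\sP\Bigl(X^2+\bigl((X^\Gamma)^2\bigr)^\Gamma\Bigr)\;,\qquad\gamma=\frac{m^2-1-2N}{(N)_3^2}=O(N^{-5})\;.
\ee
\end{Prop}

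\begin{proof}
The first identity is Prop.~\ref{prop:moments} for $n=1$. For the second, $\la A,\bar\Sigma_1\ra=m\int\la\Pi_x,A\ra\la\Pi_x,X\ra\,dx$. As $X\in\cV$, the only surviving term in \eqref{eq:moments} has a transposition in every color, and equals $\la A,X\ra$.

Let $D=2$. By \eqref{eq:l2}, $\bar\ell_{x,2}=q_x(X)-\bE\,q_x(X)$. We compute the trilinear form associated with $\sP\int\Pi_x\,q_x(\cdot)\,dx$ on elements $X_i=A_i\otimes B_i$ of $\cV$, for $i=1,2,3$. Set $t(A)=\Tr\bigl(\{A_1,A_2\}A_3\bigr)$, where $\{\cdot,\cdot\}$ is the anticommutator, and define $t(B)$ likewise. Only the two $3$-cycles survive in each color, so
\[
\int\prod_{i=1}^3\la\Pi_x,X_i\ra\,dx=\frac{t(A)\,t(B)}{(N)_3^2}\;.
\]
Next, $\Tr(\tau(x_1,v)A_i)=\sqrt2\re(v^*A_ix_1)$. Summing over a real orthonormal basis of $x_1^\perp$ gives
\[
\sum_v\Tr\bigl(\tau(x_1,v)A_1\bigr)\Tr\bigl(\tau(x_1,v)A_2\bigr)=x_1^*\{A_1,A_2\}x_1-2\,(x_1^*A_1x_1)(x_1^*A_2x_1)\;.
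\]
The integral of this expression against $x_1^*A_3x_1$ is
\[
t(A)\Bigl(\frac1{(N)_2}-\frac2{(N)_3}\Bigr)=\frac{N\,t(A)}{(N)_3}\;.
\]
Each of the spaces $T_{x,1}$ and $T_{x,2}$ thus contributes $N$ times as much as the line $\bR\Pi_x$, and the trilinear form is $\frac\gamma2\,t(A)\,t(B)$. Now
\[
t(A)\,t(B)=\bigl\la\{X_1,X_2\}+\{X_1^\Gamma,X_2^\Gamma\}^\Gamma,\,X_3\bigr\ra\;,
\]
so by linearity $\sP\int\Pi_x\,q_x(X)\,dx$ is the right hand side of \eqref{eq:second}. Its mean is zero: $\bE X^2$ commutes with all local unitaries, so it is a multiple of $\one$, and $\sP\one=0$.
\end{proof}

\subsection{Exact expression of the two-point function}

\begin{Th}\label{thm:kernel}
Let $x,y$ have overlaps $u\in(0,1)^D$. Set $z=\kappa Z$ and
\be\label{eq:ag}
a_c=\frac{z(1-u_c)}{u_c-z}\;,\qquad g=\frac z{1+z+2\sum_ca_c}\;.
\ee
Let $R$ be the symmetric matrix, indexed by $\{0,1,\dots,D\}$, given by
\[
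R=Z\Bigl(\omega\omega^T-\diag\bigl(0,u_1^{-1},\dots,u_D^{-1}\bigr)\Bigr)\;,\qquad\omega_0=1\;,\quad\omega_c=\sqrt{2(1-u_c)/u_c}\;.
\]
The eigenvalues of $R$ lie in $[-1,1]$, and $K_\kappa(u)=\bE[L_xL_y]$ equals
\be\label{eq:kernel}
K_\kappa(u)=\frac{e^{m^2g}}{\sqrt{\det(1-\kappa^2R^2)}}\;\prod_{c=1}^D\Bigl(1-\frac{z^2}{u_c^2}\Bigr)^{-1/2}\Bigl(1-\frac{z^2}{u_c}\Bigr)^{-(N-2)}\;.
\ee
\end{Th}

\begin{proof}
We first find bases of $J_x$ and $J_y$ with a symmetric matrix of inner products. Multiplying $y_c$ by a phase does not change $\Pi_y$ or $J_y$, so we may write
\[
y_c=\sqrt{u_c}\,x_c+\sqrt{1-u_c}\,v_c\;,\qquad w_c=\sqrt{1-u_c}\,x_c-\sqrt{u_c}\,v_c\;,
\]
with $v_c\perp x_c$ a unit vector. Then $w_c$ is a unit vector orthogonal to $y_c$. Let $f$ run over a real orthonormal basis of $\{x_c,v_c\}^\perp$, which has $2(N-2)$ elements. In the color $c$, we match the two orthonormal families
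\[
x_cx_c^*,\ \tau(x_c,v_c),\ \tau(x_c,iv_c),\ \tau(x_c,f)\qquad\text{and}\qquad y_cy_c^*,\ \tau(y_c,w_c),\ \tau(y_c,iw_c),\ \tau(y_c,f)\;.
\]
Their inner products follow from the identities
\begin{align*}
\Tr\bigl(x_cx_c^*\,\tau(y_c,w)\bigr)&=\sqrt2\re\bigl[(x_c^*y_c)(w^*x_c)\bigr]\;,\\
\Tr\bigl(\tau(x_c,v)\,\tau(y_c,w)\bigr)&=\re\bigl[(v^*y_c)(w^*x_c)+(v^*w)(y_c^*x_c)\bigr]\;,
\end{align*}
and form the block diagonal matrix
\[
\begin{pmatrix}u_c&\sqrt{2u_c(1-u_c)}\\ \sqrt{2u_c(1-u_c)}&1-2u_c\end{pmatrix}\;\oplus\;(-1)\;\oplus\;\sqrt{u_c}\;\mathrm{id}_{2(N-2)}\;.
\]
Taking tensor products, we obtain orthonormal bases of $J_x$ and $J_y$ whose matrix of inner products is
\be\label{eq:gram}
R\;\oplus\;\bigoplus_{c=1}^D\Bigl[\Bigl(-\frac Z{u_c}\Bigr)\oplus\frac Z{\sqrt{u_c}}\;\mathrm{id}_{2(N-2)}\Bigr]\;.
\ee
Here the index $0$ of $R$ corresponds to $\Pi_x$ and $\Pi_y$, and the index $c$ to $\tau(x_c,v_c)$ and $\tau(y_c,w_c)$. A matrix of inner products between two orthonormal families has norm at most $1$.

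Since \eqref{eq:gram} is symmetric, one orthogonal change of basis, applied to both bases, makes it diagonal. The coordinates of $G$ then split into independent pairs, whose correlations are the eigenvalues of \eqref{eq:gram}. The vectors $\Pi_x$ and $\Pi_y$ still have the same coordinates in their respective bases. Applying \eqref{eq:mehler2} to each pair in \eqref{eq:L} gives \eqref{eq:kernel}, with $1-[(1+\kappa R)^{-1}]_{00}$ in place of $g$.

Finally, $1+\kappa R=\Delta+z\,\omega\omega^T$ with $\Delta=\diag(1,1-z/u_1,\dots,1-z/u_D)$, which is invertible because $z\le\kappa u_c$. We have $z\,\omega^T\Delta^{-1}\omega=z+2\sum_ca_c$ and $(\Delta^{-1}\omega)_0=1$. The Sherman--Morrison formula gives $[(1+\kappa R)^{-1}]_{00}=1-g$.
\end{proof}

When we integrate $K_\kappa$ against $\nu$, the factors with exponent $N-2$ combine into $e^{-(N-2)\Psi}$, where
\[
\Psi=\sum_{c=1}^D\log\frac{1-z^2/u_c}{1-u_c}\;.
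\]
This has to compensate the factor $e^{m^2g}=e^{(N-2)\lambda^2g}$. The next lemma shows that it does for $\lambda<\Lambda_D$.

\begin{Lem}\label{lem:key}
For all $u\in(0,1)^D$,
\[
\Psi\ge\Lambda_D^2\;g\qquad\text{and}\qquad\Psi\ge\sum_{c=1}^D\log\bigl(1+(1-\kappa^2)u_c\bigr)\;.
\]
\end{Lem}

\begin{proof}
By \eqref{eq:ag}, $a_c>0$ and
\[
1+\frac z{a_c}=\frac{1-z}{1-u_c}\;,\qquad1+\frac z{1+a_c}=\frac{1-z^2/u_c}{1-z}\;.
\]
Hence the $c$-th term of $\Psi$ is
\[
\int_{a_c}^{a_c+z}\frac{dt}t+\int_{a_c+1}^{a_c+1+z}\frac{dt}t\;.
\]
The two intervals are the two ends, each of length $z<1$, of $[a_c,a_c+1+z]$. For a convex function, the sum of the values at two points symmetric about the midpoint increases with their distance to it. The mean of $1/t$ over the two ends is therefore at least its mean over the whole interval, which gives
\[
\Psi\ge\frac{2z}{1+z}\sum_{c=1}^D\log\Bigl(1+\frac{1+z}{a_c}\Bigr)\;.
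\]
The summand is a convex function of $a_c$. Set $y=D(1+z)/\sum_ca_c$. Then $z/(1+z)=g\,(1+2D/y)$, and Jensen's inequality yields
\[
\Psi\ge\frac{2Dz}{1+z}\log(1+y)=g\cdot2D\Bigl(1+\frac{2D}y\Bigr)\log(1+y)\ge\Lambda_D^2\;g\;.
\]
For the second bound we use $z\le\kappa u_c$:
\[
\frac{1-z^2/u_c}{1-u_c}=1+\frac{u_c\,(1-z^2/u_c^2)}{1-u_c}\ge1+(1-\kappa^2)u_c\;.\qedhere
\]
\end{proof}

\subsection{The remainder of the expansion}

\begin{Prop}\label{prop:remainder}
For $j\in\{2,3\}$ and $N$ large enough,
\be\label{eq:remainder}
\bE\,\|\Sigma_{\ge j}\|_2^2\le\frac CM\,\biggl(\frac{\log^{2D}N}{N^{D-1}}\biggr)^{j}\;.
\ee
The same bound holds for $\bar\Sigma_{\ge j}$.
\end{Prop}

\begin{proof}
Set $b_k(u)=\bE[\ell_{x,k}\,\ell_{y,k}]$. By orthogonality of the chaoses, $K_\kappa=\sum_k\kappa^kb_k$ for every $\kappa\in[0,1)$, with $m$ held fixed, and
\be\label{eq:remint}
\bE\,\|\Sigma_{\ge j}\|_2^2=\int Z\,\Bigl(K_\kappa(u)-\sum_{k<j}\kappa^kb_k(u)\Bigr)\,d\nu(u)\;.
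\ee
Let $\delta=N^{-1}\log^2N$. We split the integral according to whether $\max_cu_c$ exceeds $\delta$.

\emph{Large overlaps.} In \eqref{eq:kernel}, the determinant and the factors with exponent $-1/2$ contribute at most $(1-\kappa^2)^{-(2D+1)/2}$. By Lemma~\ref{lem:key},
\[
K_\kappa(u)\,d\nu(u)\le CN^D\exp\Bigl(-(N-2)\bigl(1-\lambda^2/\Lambda_D^2\bigr)\Psi\Bigr)\,du\;,
\]
and $\Psi\ge c\,\delta$ if some $u_c>\delta$. So $K_\kappa$ contributes at most $CN^De^{-c\log^2N}$ on this region. For $k\le2$ we have $|b_k|\le\bE\,\ell_{x,k}^2\le CN^2$, and the region has measure at most $De^{-(N-1)\delta}$. Its total contribution to \eqref{eq:remint} is thus smaller than any power of $1/N$.

\emph{Small overlaps.} Suppose that all $u_c\le\delta$. We view the right hand side of \eqref{eq:kernel} as a function $K_\zeta(u)$ of a complex variable $\zeta$ replacing $\kappa$, in the disc
\[
|\zeta|\le\Theta\;,\qquad\Theta=\frac1{N\delta^D}=\frac{N^{D-1}}{\log^{2D}N}\;.
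\]
In this disc, $z=\zeta Z$ satisfies
\[
|z|\le\frac1N\;,\qquad\frac{|z|}{u_c}\le\frac1{\log^2N}\;,\qquad\frac{|z|^2}{u_c}\le\frac1{N\log^2N}\;.
\]
It follows that $\|\zeta R\|$ and the $|a_c|$ are $O(\log^{-2}N)$, that $m^2g=O(1)$, and that the factors with exponent $-(N-2)$ are bounded. For large $N$, the function $K_\zeta(u)$ is therefore holomorphic and bounded by $C$ in the disc, uniformly in $u$. Its Taylor coefficients are the $b_k(u)$, so Cauchy's estimate gives $|b_k(u)|\le C\Theta^{-k}$. As $\Theta\to\infty$, the bracket in \eqref{eq:remint} is at most $C\Theta^{-j}$ in absolute value. Together with $\int Z\,d\nu=1/M$, this proves \eqref{eq:remainder}.

The last assertion holds because conditional expectation contracts $L^2$.
\end{proof}

\section{Asymptotics of the gauge of the separable states}\label{sec:asympt}

\subsection{Main result}

\begin{Th}\label{thm:main}
Let $D\ge2$, and let $G_0$ be a traceless GUE matrix on $(\bC^N)^{\otimes D}$ as in Sec.~\ref{sec:prereq}. As $N\to\infty$,
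\be\label{eq:main}
\frac{\sr(G_0)}{N^{2D-1/2}}\longrightarrow\frac1{\Lambda_D}\qquad\text{and}\qquad\frac{\sh(G_0)}{\sqrt N}\longrightarrow\Lambda_D\qquad\text{in }L^1\;.
\ee
\end{Th}

\begin{proof}
See Sec.~\ref{sub:proof}.
\end{proof}

For comparison, the bound \eqref{eq:GB} gives $\bE\,\sr(G_0)=O(N^{2D})$, and the method of \cite{ASY} gives $O(N^{2D-1/2}\log N)$.

\subsection{Proof of Theorem \ref{thm:main}}\label{sub:proof}

There are four steps.
\begin{itemize}
\item[-] \emph{The gauge for $D\ge3$.} All the terms of $\bar\Sigma$ beyond the first order fit in the Gurvits--Barnum ball, and we obtain
\be\label{eq:rupper}
\limsup_{N\to\infty}\;\frac{\sqrt N}{M^2}\,\bE\,\sr(G_0)\le\frac1{\Lambda_D}\;.
\ee
\item[-] \emph{The gauge for $D=2$.} The second order term is now too large for that ball. We compare it with the first order term, and obtain \eqref{eq:rupper} again.
\item[-] \emph{The support function.} The Kac--Rice formula gives
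\be\label{eq:hupper}
\limsup_{N\to\infty}\;\frac1{\sqrt N}\,\bE\,\sh(G_0)\le\Lambda_D\;.
\ee
\item[-] \emph{Conclusion.} By the duality \eqref{eq:duality}, each of the two upper bounds implies that the other is attained.
\end{itemize}

\paragraph{The gauge for $D\ge3$.}
Fix $\kappa\in(0,1)$ and $\lambda\in(0,\Lambda_D)$. For any $D\ge2$, Prop.~\ref{prop:low} gives
\[
\alpha X=\bar\Sigma-\frac{\one}M-\bar\Sigma_{\ge2}\;,\qquad\alpha=\frac{\sqrt\kappa\,m}{(N)_2^D}\sim\sqrt\kappa\,\lambda\,\frac{\sqrt N}{M^2}\;.
\]
We have $\sr(\bar\Sigma)\le0$ because $\bar\Sigma\in\cC$, and $\sr(-\one/M)=1$. By subadditivity,
\be\label{eq:basic}
\alpha\,\bE\,\sr(X)\le1+\bE\,\sr(-\bar\Sigma_{\ge2})\;.
\ee
If $D\ge3$, then \eqref{eq:GB} and Prop.~\ref{prop:remainder} give
\[
\bE\,\sr(-\bar\Sigma_{\ge2})\le C\sqrt M\;\frac{\log^{2D}N}{N^{D-1}}=C\,N^{1-D/2}\log^{2D}N\longrightarrow0\;,
\]
and therefore
\be\label{eq:rX}
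\limsup_{N\to\infty}\;\alpha\,\bE\,\sr(X)\le1\;.
\ee

It remains to pass from $X$ to $G_0$, and this works for all $D\ge2$. We have $\bE\|G_0-X\|_2^2\le M^2-(N^2-1)^D\le DM^2/N^2$. By \eqref{eq:GB},
\[
\bE\,\sr(G_0)\le\bE\,\sr(X)+CM^2/N\;,
\]
and the last term is $o(M^2/\sqrt N)$. So \eqref{eq:rX} bounds the left hand side of \eqref{eq:rupper} by $1/(\sqrt\kappa\lambda)$. Letting $\kappa\to1$ and $\lambda\to\Lambda_D$ proves \eqref{eq:rupper}.

\paragraph{The gauge for $D=2$.}
It is enough to establish \eqref{eq:rX}. Here $M=N^2$, and we decompose
\[
\bar\Sigma_{\ge2}=\kappa\,\sP\bar\Sigma_2+\kappa\,(1-\sP)\bar\Sigma_2+\bar\Sigma_{\ge3}\;.
\]
Prop.~\ref{prop:remainder} gives
\[
\bE\|\bar\Sigma_{\ge3}\|_2\le CN^{-5/2}\log^6N\;,\qquad\bE\|\kappa\bar\Sigma_2\|_2\le\bigl(\bE\|\Sigma_{\ge2}\|_2^2\bigr)^{1/2}\le CN^{-2}\log^4N\;.
\]
Using \eqref{eq:GB} for the third term and \eqref{eq:local} for the second, we find
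\be\label{eq:twosmall}
\bE\,\sr(-\bar\Sigma_{\ge3})+\bE\,\sr\bigl(-\kappa(1-\sP)\bar\Sigma_2\bigr)\le CN^{-1/2}\log^6N\;.
\ee

For the first term we use decoupling. Let $X'$ be an independent copy of $X$. Then $X_\pm=(X\pm X')/\sqrt2$ are also two independent copies of $X$, and $X^2-X'^2=\{X_+,X_-\}$. As $\bE\,\sP(X'^2)=0$,
\[
\sP(X^2)=\bE\bigl[\,\sP\{X_+,X_-\}\;\big|\;X\,\bigr]\;.
\]
Given $X_-$, the map $B\mapsto\pm\sP\{B,X_-\}$ on $\cV$ has norm at most $2\|X_-\|_\infty$. Jensen's inequality and \eqref{eq:contraction} yield
\[
\bE\,\sr\bigl(\pm\sP(X^2)\bigr)\le2\,\bE\|X\|_\infty\;\bE\,\sr(X)\le CN\;\bE\,\sr(X)\;,
\]
where $\bE\|X\|_\infty\le\bE\|G\|_\infty$ because $X=\bE[G\,|\,X]$. By the invariance under $\Gamma$, the same bound holds for $\sP((X^\Gamma)^2)^\Gamma$. From \eqref{eq:second} we deduce
\be\label{eq:self}
\bE\,\sr(-\kappa\,\sP\bar\Sigma_2)\le CN^{-4}\;\bE\,\sr(X)\le CN^{-1/2}\,\alpha\;\bE\,\sr(X)\;,
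\ee
since $\alpha$ has order $N^{-7/2}$. The quantity $\bE\,\sr(X)$ is finite. Inserting \eqref{eq:twosmall} and \eqref{eq:self} in \eqref{eq:basic} thus gives
\[
\bigl(1-CN^{-1/2}\bigr)\,\alpha\,\bE\,\sr(X)\le1+CN^{-1/2}\log^6N\;,
\]
which proves \eqref{eq:rX}.

\paragraph{The support function.}
We have $\bE\,\sh(G_0)=\bE\,\sh(G)$. Set $n=2N$, and identify the unit sphere of $\bC^N$ with $S^{n-1}\subset\bR^n$. On $(S^{n-1})^D$, consider the field
\[
F(x)=\sum_{i_1,j_1,\dots,i_D,j_D}g_{i_1j_1\dots i_Dj_D}\prod_{c=1}^Dx_{c,i_c}\,x_{c,j_c}\;,
\]
with independent real standard Gaussian coefficients. Its covariance is $\prod_c(\re x_c^*y_c)^2$. This is at most the covariance $Z$ of the field $\la\Pi_x,G\ra$, with equality for $x=y$. By Slepian's inequality \cite[Section 2.2]{AT}, $\bE\,\sh(G)\le\bE\max F$. Moreover $\max F$ is a $1$-Lipschitz function of the coefficients, so its variance is at most $1$. It therefore suffices to show that
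\be\label{eq:Fgoal}
\bP\bigl(\max F\ge\theta_0\sqrt N\bigr)\longrightarrow0\qquad\text{for every }\theta_0>\Lambda_D\;.
\ee

The law of $F$ is invariant under $O(n)^D$. Let $d=D(n-1)$, and expand $F$ to second order in the chart $x_c=(v_c,\sqrt{1-|v_c|^2})$. At $v=0$, the value of $F$ is a standard Gaussian $\xi$, the gradient has $d$ independent entries of variance $2$, and the Hessian is $H-2\xi$. Here $H$ is a symmetric $d\times d$ matrix with independent centered Gaussian entries, up to symmetry. Off the diagonal, their variance is $2$ within a color and $4$ between different colors. On the diagonal it is $4$. The value, the gradient and $H$ involve disjoint sets of coefficients, so they are independent.

The maximum of $F$ is attained at a critical point with nonpositive Hessian. The Kac--Rice formula \cite[Chapter 12]{AT} bounds the probability in \eqref{eq:Fgoal} by
\be\label{eq:KR}
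|S^{n-1}|^D\,(4\pi)^{-d/2}\;\bE\Bigl[\det(2\xi-H)\;;\ 2\xi-H\ge0,\ \xi\ge\theta_0\sqrt N\Bigr]\;.
\ee

We bound the determinant by concentration of the spectral measure, as in \cite{GZ,BBM}. Recall that $p=2D$, and set $\varsigma^2=4N(p-1)$. In each row of $H/\varsigma$ the variances are $O(1/N)$ and their sum tends to $1$. By Wigner's theorem for such variance profiles \cite{AZ}, the mean spectral measure of $H/\varsigma$ converges weakly to the semicircle law on $[-2,2]$. Its second moment is bounded, so the convergence also holds in the Wasserstein distance $W_1$.

Write $\xi=\theta\sqrt N$ and $\mu=2\xi/\varsigma=\theta/\sqrt{p-1}$. The map $y\mapsto(y+p)/\sqrt{1+y}$ increases from $2\sqrt{p-1}$ to $\infty$ on $[p-2,\infty)$. By \eqref{eq:Lambda}, we can parametrize $\theta\ge\theta_0$ as
\be\label{eq:param}
\theta=\frac{y+p}{\sqrt{1+y}}\;,\qquad y\ge y_0>y_*\;,
\ee
and $\eta=\theta_0/\sqrt{p-1}-2$ is positive. The function $f_\mu(t)=\log\max(\mu-t,\eta)$ is $\eta^{-1}$-Lipschitz, and equals $\log(\mu-t)$ on $[-2,2]$. On the event $2\xi-H\ge0$,
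\[
\det(2\xi-H)\le\varsigma^d\exp\Tr f_\mu(H/\varsigma)\;.
\]
As a function of the standardized entries of $H$, the trace is Lipschitz with constant $\sqrt{8d}/(\eta\varsigma)=O(1)$. Gaussian concentration and the convergence in $W_1$ give, uniformly in $\theta\ge\theta_0$,
\[
\bE_H\exp\Tr f_\mu(H/\varsigma)\le\exp\bigl(d\,\Omega(\mu)+o(N)\bigr)\;,
\]
where $\Omega(\mu)$ is the integral of $\log(\mu-t)$ against the semicircle law. If $\mu=w+1/w$ with $w\ge1$, then $\Omega(\mu)=\log w+1/(2w^2)$, which is positive. In the parametrization \eqref{eq:param}, $w^2=(1+y)/(p-1)$.

By Stirling's formula, $|S^{n-1}|^D(4\pi)^{-d/2}\varsigma^d=(e(p-1))^{DN}e^{o(N)}$. Since $d\le2DN$, the quantity \eqref{eq:KR} is at most
\[
e^{o(N)}\int_{\theta_0}^\infty\exp\Bigl(DN\Bigl[1+\log(p-1)+2\,\Omega(\mu)-\frac{\theta^2}p\Bigr]\Bigr)\,d\theta\;.
\]
The bracket equals
\[
\log(1+y)+\frac{y+p}{1+y}-\frac{(y+p)^2}{p(1+y)}=\chi(y)\;.
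\]
It is at most $\chi(y_0)<0$ on the range of integration, and behaves like $-\theta^2/p$ at infinity. The integral is therefore exponentially small, which proves \eqref{eq:Fgoal} and \eqref{eq:hupper}.

\paragraph{Conclusion.}
Consider the nonnegative random variables
\[
a=\frac{\sh(G_0)}{\Lambda_D\sqrt N}\;,\qquad b=\frac{\Lambda_D\sqrt N\;\sr(G_0)}{M^2}\;.
\]
By \eqref{eq:duality},
\[
0\le(\sqrt a-\sqrt b)^2\le a+b-2\|G_0\|_2/M\;.
\]
By \eqref{eq:rupper} and \eqref{eq:hupper}, the mean of the right hand side tends to $0$. Hence $a+b\to2$ in $L^1$ and $\sqrt a-\sqrt b\to0$ in $L^2$. The Cauchy--Schwarz inequality then gives $a-b\to0$ in $L^1$. So $a$ and $b$ both tend to $1$ in $L^1$, which is \eqref{eq:main}.\qed

\subsection{The threshold for random induced states}

We now return to the states \eqref{eq:induced}, and set $B_s=M\sqrt s\,(\rho_s-\one/M)\in\bH_0$. The following lemma is a version in probability of the comparison principle of \cite{ASY}, and we prove it by their argument. It rests on a known spectral fact \cite{ASY}, \cite[Chapter 6]{AS17}. When $M\to\infty$ and $s/M\to\infty$, the spectral measures of $B_s/\sqrt M$ and of $G_0/\sqrt M$ converge in probability to the semicircle law, and their extreme eigenvalues converge to $\pm2$.

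\begin{Lem}\label{lem:transfer}
Suppose that $s/M\to\infty$. There is a coupling of $B_s$ and $G_0$ with the following property. For any sequence of positively homogeneous, subadditive functions $\varphi:\bH_0\to[0,\infty)$, not identically zero,
\[
\frac{\varphi(B_s)-\varphi(G_0)}{\bE\,\varphi(G_0)}\longrightarrow0\qquad\text{in probability}.
\]
\end{Lem}

\begin{proof}
Both laws are invariant under conjugation by $U(M)$. We realize the two matrices as $V\diag(\bm b)V^*$ and $V\diag(\bm g)V^*$, where the eigenvalues are in decreasing order and $V$ is a Haar unitary independent of $(\bm b,\bm g)$. By the fact recalled above, $\|\bm b-\bm g\|_\infty/\sqrt M\to0$ in probability.

On vectors of $\bR^M$ with zero sum, the function $\Phi(\bm v)=\bE_V\,\varphi(V\diag(\bm v)V^*)$ is convex, positively homogeneous and invariant under permutations. Let $\bm v$ and $\bm w\ne0$ be two such vectors. The sum of the $k$ largest entries of $\bm v$ is at most $\min(k,M-k)\|\bm v\|_\infty$. For $\bm w$, this sum is concave in $k$, vanishes at $0$ and $M$, and has maximum $\|\bm w\|_1/2$. It is thus at least $\min(k,M-k)\|\bm w\|_1/(2M)$.

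It follows that $\|\bm w\|_1\bm v$ is majorized by $2M\|\bm v\|_\infty\bm w$, and hence is a convex combination of its permutations. Therefore $\|\bm w\|_1\Phi(\bm v)\le2M\|\bm v\|_\infty\Phi(\bm w)$. Averaging over $\bm w$ distributed as the spectrum of $G_0$, we get
\[
\Phi(\bm v)\le C\,\frac{\|\bm v\|_\infty}{\sqrt M}\;\bE\,\varphi(G_0)\;.
\]
Now $|\varphi(B_s)-\varphi(G_0)|\le\varphi(B_s-G_0)+\varphi(G_0-B_s)$. We conclude by Markov's inequality, conditionally on $(\bm b,\bm g)$, with $\bm v=\pm(\bm b-\bm g)$.
\end{proof}

\begin{Th}\label{thm:threshold}
Let $D\ge2$ and $s_*=N^{2D-1}/\Lambda_D^2$.
\begin{enumerate}
\item For every $\varepsilon\in(0,1)$,
\[
\sup_{s\le(1-\varepsilon)s_*}\bP(\rho_s\in\Sep)\longrightarrow0\;,\qquad\inf_{s\ge(1+\varepsilon)s_*}\bP(\rho_s\in\Sep)\longrightarrow1\;.
\]
\item If $s/N^D\to\infty$, then, in probability,
\be\label{eq:robust}
\sqrt{\frac s{s_*}}\;\;\sr\Bigl(\rho_s-\frac{\one}M\Bigr)\longrightarrow1\;,\qquad\sqrt{\frac s{s_*}}\;\;\frac{\Tr\rho_s^2-1/M}{\sh(\rho_s)-1/M}\longrightarrow1\;.
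\ee
\end{enumerate}
\end{Th}

\begin{proof}
Apply Lemma~\ref{lem:transfer} to $\sr$, $\sh$ and $\|\cdot\|_2$. By Thm.~\ref{thm:main}, in probability,
\[
\sr(B_s)\sim\frac{M^2}{\Lambda_D\sqrt N}=M\sqrt{s_*}\;,\qquad\sh(B_s)\sim\Lambda_D\sqrt N=\frac M{\sqrt{s_*}}\;,\qquad\|B_s\|_2\sim M\;.
\]
Since $\rho_s-\one/M=B_s/(M\sqrt s)$, this is \eqref{eq:robust}.

For the first assertion it suffices to consider an arbitrary sequence $s=s(N)$, and we may pass to subsequences. If $s\ge(1+\varepsilon)s_*$, then $s/N^D\to\infty$. By \eqref{eq:robust}, $\sr(\rho_s-\one/M)\le1$ with probability tending to one.

Suppose now that $s\le(1-\varepsilon)s_*$ and $s\to\infty$. Let $N'$ be the least integer such that $s\le(1-\varepsilon)N'^{\,2D-1}/\Lambda_D^2$. Then $N'\le N$, $N'\to\infty$, and the ratio of the two sides tends to $1$. The normalized compression of $\rho_s$ to $(\bC^{N'})^{\otimes D}$ is an induced state with the same $s$, and it is separable whenever $\rho_s$ is. By \eqref{eq:robust} in dimension $N'$, it is entangled with probability tending to one.

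Finally, suppose that $s$ is bounded. The product vectors form a projective variety of dimension $D(N-1)$ in a space of dimension $M-1$. For large $N$, the range of $\rho_s$ almost surely contains none of them, so $\rho_s$ is entangled.
\end{proof}

\begin{Rk}
Every separable state satisfies $\Tr\rho^2\le\sh(\rho)$. By \eqref{eq:robust}, this single inequality detects the entanglement of $\rho_s$ right up to the threshold. In other words, $\sh(\rho_s)\one-\rho_s$ is an asymptotically optimal entanglement witness. For $N^D\ll s\le(1-\varepsilon)s_*$, the random robustness of $\rho_s$ is asymptotic to $\sqrt{s_*/s}-1$.
\end{Rk}

\section{Interpretation in terms of volumes}\label{sec:volume}

Let $\mathcal K=\Sep-\one/M$. It is a convex body in $\bH_0$, which has dimension $M^2-1$. The \emph{volume radius} $\vrad(\mathcal K)$ is the radius of the Euclidean ball with the same volume. The \emph{mean width} is $w(\mathcal K)=\bE\,\sh(\vartheta)$, where $\vartheta$ is uniform on the unit sphere of $\bH_0$. The polar body $\mathcal K^\circ$ has gauge $\sh$ and support function $\sr$. The operators of trace one that are nonnegative on $\Sep$, that is, the states and the normalized entanglement witnesses, form the set $(\one-\mathcal K^\circ)/M$.

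In the direction $\vartheta$, the boundary of $\mathcal K$ is at distance $1/\sr(\vartheta)$ from the origin, and the supporting hyperplane is at distance $\sh(\vartheta)$. Thm.~\ref{thm:main} says that these two distances agree in most directions, as they would for a ball. This is so even though $\mathcal K$ has inradius of order $1/M$ and outradius close to $1$.

\begin{Th}\label{thm:volume}
For every $D\ge2$, as $N\to\infty$,
\[
\vrad(\mathcal K)\sim w(\mathcal K)\sim\Lambda_D\,N^{1/2-D}\;,\qquad\vrad(\mathcal K^\circ)\sim w(\mathcal K^\circ)\sim\Lambda_D^{-1}\,N^{D-1/2}\;.
\]
In particular, \eqref{eq:volintro} holds.
\end{Th}

\begin{proof}
The direction $\vartheta=G_0/\|G_0\|_2$ is independent of $\|G_0\|_2$, and $\bE\|G_0\|_2\sim M$. Thm.~\ref{thm:main} therefore gives
\[
w(\mathcal K)=\bE\,\sh(\vartheta)\sim\Lambda_D\frac{\sqrt N}M\;,\qquad w(\mathcal K^\circ)=\bE\,\sr(\vartheta)\sim\frac M{\Lambda_D\sqrt N}\;.
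\]
In polar coordinates, $\vrad(\mathcal K)^{M^2-1}=\bE\,\sr(\vartheta)^{-(M^2-1)}$. Jensen's inequality bounds this from below, and Urysohn's inequality \cite[Chapter 4]{AS17} from above:
\[
\frac1{w(\mathcal K^\circ)}\le\vrad(\mathcal K)\le w(\mathcal K)\;.
\]
The two bounds are asymptotically equal. The same argument applies with $\mathcal K$ and $\mathcal K^\circ$ exchanged.

The volume of the set of all states on $\bC^M$ was computed in \cite{ZS}, and its volume radius is asymptotic to $e^{-1/4}M^{-1/2}$, see \cite{Sza}. Dividing gives \eqref{eq:volintro}.
\end{proof}

For two parties, a state drawn from the flat measure on the states of $\bC^N\otimes\bC^N$ is thus separable with probability
\[
\biggl(\frac{e^{1/4}\Lambda_2+o(1)}{\sqrt N}\biggr)^{N^4-1}\;,\qquad e^{1/4}\Lambda_2\approx4.61\;.
\]

\begin{thebibliography}{99}

\bibitem{AT} R.~J.~Adler and J.~E.~Taylor, \emph{Random Fields and Geometry}, Springer, 2007.

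\bibitem{AZ} G.~W.~Anderson and O.~Zeitouni, A CLT for a band matrix model, Probab. Theory Related Fields 134 (2006).

\bibitem{Aub} G.~Aubrun, Partial transposition of random states and non-centered semicircular distributions, Random Matrices Theory Appl. 1 (2012).

\bibitem{AN} G.~Aubrun and I.~Nechita, Realigning random states, J. Math. Phys. 53 (2012).

\bibitem{AS06} G.~Aubrun and S.~J.~Szarek, Tensor products of convex sets and the volume of separable states on $N$ qudits, Phys. Rev. A 73 (2006).

\bibitem{AS17} G.~Aubrun and S.~J.~Szarek, \emph{Alice and Bob Meet Banach}, American Mathematical Society, 2017.

\bibitem{ASY} G.~Aubrun, S.~J.~Szarek and D.~Ye, Entanglement thresholds for random induced states, Comm. Pure Appl. Math. 67 (2014).

\bibitem{ABC} A.~Auffinger, G.~Ben Arous and J.~\v{C}ern\'y, Random matrices and complexity of spin glasses, Comm. Pure Appl. Math. 66 (2013).

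\bibitem{BS} E.~Bates and Y.~Sohn, Balanced multi-species spin glasses, preprint, 2025.

\bibitem{BBM} G.~Ben Arous, P.~Bourgade and B.~McKenna, Exponential growth of random determinants beyond invariance, Probab. Math. Phys. 3 (2022).

\bibitem{CGL} B.~Collins, R.~Gurau and L.~Lionni, The tensor Harish-Chandra--Itzykson--Zuber integral I: Weingarten calculus and a generalization of monotone Hurwitz numbers, arXiv:2010.13661.

\bibitem{CGL2} B.~Collins, R.~Gurau and L.~Lionni, The tensor Harish-Chandra--Itzykson--Zuber integral II: detecting entanglement in large quantum systems, Comm. Math. Phys. 401 (2023).

\bibitem{CS} A.~Crisanti and H.-J.~Sommers, The spherical $p$-spin interaction spin glass model: the statics, Z. Phys. B 87 (1992).

\bibitem{DM} S.~Dartois and B.~McKenna, Injective norm of real and complex random tensors I: from spin glasses to geometric entanglement, preprint, 2024.

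\bibitem{GZ} A.~Guionnet and O.~Zeitouni, Concentration of the spectral measure for large matrices, Electron. Commun. Probab. 5 (2000).

\bibitem{GB} L.~Gurvits and H.~Barnum, Separable balls around the maximally mixed multipartite quantum states, Phys. Rev. A 68 (2003).

\bibitem{HLW} P.~Hayden, D.~W.~Leung and A.~Winter, Aspects of generic entanglement, Comm. Math. Phys. 265 (2006).

\bibitem{Jan} S.~Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

\bibitem{Lan} C.~Lancien, $k$-extendibility of high-dimensional bipartite quantum states, Random Matrices Theory Appl. 5 (2016).

\bibitem{McK} B.~McKenna, Complexity of bipartite spherical spin glasses, Ann. Inst. Henri Poincar\'e Probab. Stat. 60 (2024).

\bibitem{MRZ} A.~Montanari, D.~Reichman and O.~Zeitouni, On the limitation of spectral methods: from the Gaussian hidden clique problem to rank one perturbations of Gaussian tensors, IEEE Trans. Inform. Theory 63 (2017).

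\bibitem{Sub} E.~Subag, The complexity of spherical $p$-spin models: a second moment approach, Ann. Probab. 45 (2017).

\bibitem{Sub2} E.~Subag, TAP approach to multispecies spherical spin glasses II: the free energy of the pure models, Ann. Probab. 51 (2023).

\bibitem{Sza} S.~J.~Szarek, Volume of separable states is super-doubly-exponentially small in the number of qubits, Phys. Rev. A 72 (2005).

\bibitem{VT} G.~Vidal and R.~Tarrach, Robustness of entanglement, Phys. Rev. A 59 (1999).

\bibitem{ZHSL} K.~\.Zyczkowski, P.~Horodecki, A.~Sanpera and M.~Lewenstein, Volume of the set of separable states, Phys. Rev. A 58 (1998).

\bibitem{ZS} K.~\.Zyczkowski and H.-J.~Sommers, Hilbert--Schmidt volume of the set of mixed quantum states, J. Phys. A 36 (2003).

\end{thebibliography}

\end{document}
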